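\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bH{{\mathbb H}}
\newcommand\bL{{\mathbb L}}
\newcommand\bP{{\mathbb P}}
\newcommand\bV{{\mathbb V}}
\newcommand\cC{{\mathcal C}}
\newcommand\cL{{\mathcal L}}
\newcommand\cP{{\mathcal P}}
\newcommand\cT{{\mathcal T}}
\newcommand\mm{{\mathfrak m}}
\newcommand\dr{{\mathfrak{dr}}}
\newcommand\fc{{\mathfrak c}}
\newcommand\smin{\smallsetminus}
\newcommand\Var{\operatorname{Var}}
\newcommand\Hom{\operatorname{Hom}}
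\newcommand\End{\operatorname{End}}

\begin{document}
\pagestyle{plain}

\title{Feynman periods and motives of graph pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a pencil of hypersurfaces to a primitive Feynman graph, and show that the residue of the graph is carried by one absolutely irreducible motivic local system on the base of the pencil. It follows that the coaction principle holds graph by graph. The motivic periods of a single graph in dimensions $4,8,12,\ldots$, with propagators raised to the powers $1,2,3,\ldots$, span a space that is stable under the motivic Galois group. No numerators, minors or regularized integrals are needed. We also express the period as a contour integral of a generating series that counts lists of spanning trees. The Martin sequence of a $\phi^4$ graph therefore determines its period, and we show that it determines the motivic period as well. This proves one implication of a conjecture of Panzer and Yeats. The opposite implication holds in all but finitely many dimensions.
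\end{abstract}

\maketitle

\section{Introduction}

The residue of a primitive logarithmically divergent Feynman graph is a real number, called its period, which enters the beta function in every renormalization scheme. The computations of \cite{BK} suggested that these numbers are multiple zeta values, and prompted the search for a motive that accounts for them. In momentum space such a motive was constructed by Bloch, Esnault and Kreimer \cite{BEK}. In configuration space, Ceyhan and Marcolli \cite{CM} describe the residue as a Poincar\'e residue on a wonderful compactification. They prove that the compactification is mixed Tate, and they identify the polar quadrics of the propagators as the part of the geometry that remains out of control. Such a difficulty has to appear somewhere. Graph hypersurfaces are motivically as complicated as possible \cite{BB}, and non-Tate pieces occur in $\phi^4$ theory \cite{BS}, even in the class of the Feynman form \cite{BD}. One would like to know what structure the periods have once the mixed Tate picture is given up. Two conjectures address this question.

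The first is the coaction conjecture of Panzer and Schnetz \cite{PS}. It predicts that the Galois conjugates of a motivic $\phi^4$ period are linear combinations of motivic $\phi^4$ periods. Brown \cite{Br} proved a coaction principle for a much larger space, that of all periods of the graph motive relative to the standard simplex. This space contains the integrals with arbitrary polynomial numerators, together with periods that are not presented there as globally defined integrals. As he points out, there is no evident reason for the Galois group to preserve the few integrals that come from the Feynman rules of a field theory.

The second conjecture is combinatorial. Kontsevich's question on the point counts of graph hypersurfaces led to several invariants that are expected to agree when the periods agree. Panzer and Yeats \cite{PY} brought a number of them together in the Martin sequence, which counts lists of spanning trees. They conjecture that two $\phi^4$ graphs have the same period if and only if they have the same Martin sequence \cite[Conjecture 1.10]{PY}, and they ask in particular whether the period can be computed from this sequence. This has been done in several examples, see the account in \cite{Sch5}.

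Here we treat both questions with one construction. Let $\Gamma$ be a primitive graph with $\ell$ loops and graph polynomial $\Psi_\Gamma$, and put
\begin{equation}\label{introP}
P_\Gamma(s)=\int_{\bP^{2\ell-1}(\R_+)}\Big(\frac{\prod_e\alpha_e}{\Psi_\Gamma^2}\Big)^{s}\,\Omega ,
\end{equation}
where $\Omega$ is the invariant volume form of the torus. The period is $P_\Gamma(1)$. For an integer $k\geq1$, the number $P_\Gamma(k)$ is a rational multiple of the period of the same graph in the renormalizable theory $\phi\,\Box^k\phi+g\phi^4$ in dimension $4k$. We prove in Theorem \ref{thmGraphCoaction} that the span of the motivic periods $P^\mm_\Gamma(k)$ is stable under the coaction. In particular
\begin{equation}\label{introCoaction}
\Delta P^\mm_\Gamma(1)\in \big\langle P^\mm_\Gamma(1),P^\mm_\Gamma(2),P^\mm_\Gamma(3),\ldots\big\rangle_\Q\otimes\cP^\dr .
\end{equation}
Thus the coaction conjecture becomes true, for each graph separately, when this tower of $\phi^4$ theories takes the place of its first member. The same holds for every convergent scalar period with positive integer indices in even dimension.

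Next let $a_\Gamma(r)$ be the number of lists of $2r$ spanning trees of $\Gamma$ that use each edge exactly $r$ times. Up to explicit factorials this is the Martin sequence. We prove in Theorem \ref{thmMartin} that
\begin{equation}\label{introFormula}
P_\Gamma(1)=(2\pi i)^{2\ell-2}\int_{\fc}\ \sum_{r\geq0}a_\Gamma(r)z^r\,dz .
\end{equation}
The path $\fc$ leaves the origin, turns once around the first positive singularity of the series, and comes back. Hence the Martin sequence determines the period. It also determines the Hepp bound and the motivic period, and every linear relation among the sequences $a_\Gamma$ of a given loop order holds among the motivic periods. The order of any recurrence for $a_\Gamma$ bounds the number of independent Galois conjugates of the period.

The proofs use the pencil $\prod_e\alpha_e=z\Psi_\Gamma^2$. Its fibres contain two distinguished cycles: a sphere cut out by the positive orthant, and a torus whose period is the series in \eqref{introFormula}. The sphere is the variation of the torus. We show that the local system generated by the torus is motivic and absolutely irreducible. Irreducibility reduces \eqref{introCoaction} to the fact that a measure on a planar tree is determined by its moments.

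Several ingredients come from elsewhere. The positive critical point and its vanishing cycle are familiar in mirror symmetry \cite{Ga}, \cite{GI}. Mellin transforms of the resulting period are the motivic gamma functions of Golyshev, Bloch--Vlasenko \cite{BV} and Kerr \cite{Ke}, and the local computation in \S\ref{secVar} belongs to that circle of ideas. Moments of algebraic functions along paths are studied in \cite{PRY}. Promoting identities between period functions to motivic identities by means of the fixed part is in the spirit of \cite{An}, \cite{Ay}.

Two things are not proved. We do not decide whether \eqref{introCoaction} can be rewritten using four-dimensional periods alone, as \cite{PS} predicts. We also do not prove that equality of the single numbers $P_\Gamma(1)$ forces equality of Martin sequences. We obtain that implication for $P_\Gamma(s)$, with finitely many exceptional values of $s\geq1$.

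\section{Graph pencils and their compactifications}

Only three properties of the Feynman integrand will matter. We isolate them first, and then construct the compactification on which we work.

\subsection{Laurent polynomials of graphs}

Let $n\geq2$, let $T=\bG_m^n$ have coordinates $x_1,\ldots,x_n$, and let $\Omega=d\log x_1\wedge\cdots\wedge d\log x_n$. From now on $\phi$ denotes a Laurent polynomial on $T$.

\begin{Definition}\label{defAdm}
We call $\phi$ {\em admissible} if
\begin{enumerate}
\item its nonzero coefficients are positive rational numbers;
\item the origin is an interior point of its Newton polytope;
\item the differences of its exponents generate $\Z^n$.
\end{enumerate}
We then write $\psi=1/\phi$, we let $a(r)$ be the constant term of $\phi^r$, and we set
\begin{equation}
f(z)=\sum_{r\geq0}a(r)z^r,\qquad I(s)=\int_{\R_+^n}\psi^s\,\Omega .
\end{equation}
\end{Definition}

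By (1) and (2), $\phi(e^y)$ grows exponentially in $|y|$ for $y\in\R^n$. So $I(s)$ is holomorphic for $\operatorname{Re}s>0$.

The graph polynomial of a connected graph is $\Psi_\Gamma=\sum_t\prod_{e\notin t}\alpha_e$, where $t$ runs over the spanning trees. We write $\ell_\gamma$ for the loop number of a set of edges $\gamma$.

\begin{Definition}\label{defGraph}
A {\em weighted graph} is a connected graph $\Gamma$ with $N\geq3$ edges and $\ell$ loops, together with an even integer $D>0$ and positive integers $\nu_e$ such that $\sum_e\nu_e=\ell D/2$. It is {\em convergent} if $\sum_{e\in\gamma}\nu_e>\ell_\gamma D/2$ for every nonempty proper set of edges $\gamma$. It is {\em primitive} if, in addition, $D=4$ and all $\nu_e=1$. We put
\begin{equation}
\phi_\Gamma=\Psi_\Gamma^{D/2}\prod_e\alpha_e^{-\nu_e}.
\end{equation}
\end{Definition}

Since $\phi_\Gamma$ has degree zero, it is a function on the torus $\bG_m^N/\bG_m$ of dimension $n=N-1$. We write $a_\Gamma(r)$ and $P_\Gamma(s)$ for its $a(r)$ and $I(s)$. For primitive graphs this agrees with the notation of the introduction, and $n=2\ell-1$.

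\begin{Lemma}\label{lemAdm}
If $\Gamma$ is convergent, then $\phi_\Gamma$ is admissible.
\end{Lemma}

\proof
The Newton polytope of $\Psi_\Gamma$ is the base polytope of the cographic matroid. In the hyperplane $\sum_e m_e=\ell$ it is given by the inequalities $\sum_{e\in\gamma}m_e\geq\ell_\gamma$, see \cite{Ed}. The point $2\nu/D$ satisfies all of them strictly, which gives (2). In particular the edge vectors of the polytope span the hyperplane $\sum m_e=0$. Each edge vector is the difference of two coordinate vectors \cite{GGMS}. Such vectors generate the lattice of the hyperplane as soon as they span it. They are differences of exponents of $\Psi_\Gamma$, hence of $\phi_\Gamma$. This gives (3), and (1) is clear.
\endproof

\subsection{Toric models and motivic periods}

Let $\cP^\mm$ be the ring of formal periods of Nori motives over $\Q$, see \cite{HMS}. It is spanned by symbols $[M,\sigma,\omega]$, with $M$ a motive, $\sigma\in M_B^\vee$ and $\omega\in M_{dR}$, subject to bilinearity and functoriality. The coaction of the motivic Galois group is
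\begin{equation}\label{coaction}
\Delta[M,\sigma,\omega]=\sum_j\,[M,\sigma,\omega_{(j)}]\otimes[M,\omega_{(j)}^\vee,\omega]^\dr\ \in\ \cP^\mm\otimes\cP^\dr,
\end{equation}
where $\omega_{(j)}$ runs over a basis of $M_{dR}$. This ring maps to the ring of motivic periods used in \cite{Br} and \cite{PS}, compatibly with the coactions. All our results therefore hold in that ring too.

Let $\phi$ be admissible. Choose a smooth projective toric compactification $X_0$ of $T$ whose fan refines the normal fan of the Newton polytope. Let $B=X_0\smin T$, and let $Y$ be the closure of $\{\phi=0\}$. In the affine chart around a fixed point of the torus we have
\begin{equation}\label{chart}
\phi=y_1^{-b_1}\cdots y_n^{-b_n}\,h(y),\qquad b_i\geq1,
\end{equation}
where $h$ is a polynomial with nonnegative coefficients and $h(0)>0$. So $\psi$ is regular on $X_0\smin Y$ and vanishes along $B$. The closure $\sigma$ of $\R_+^n$ is a compact chain in $X_0\smin Y$ with boundary in $B$.

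\begin{Definition}
For an integer $k\geq1$ we set $\omega_k=\psi^k\Omega$ and
\begin{equation}
I^\mm(k)=[H^n(X_0\smin Y,B\smin Y),\sigma,\omega_k].
\end{equation}
For $\phi=\phi_\Gamma$ we write $P^\mm_\Gamma(k)$.
\end{Definition}

The period of $I^\mm(k)$ is $I(k)$. Any two choices of $X_0$ are dominated by a third, so $I^\mm(k)$ does not depend on the choice. The iterated blowup of $\bP^{N-1}$ used in \cite{BEK} and \cite{Br} is one such choice. Thus $P^\mm_\Gamma(k)$ is the usual motivic Feynman period of $\Gamma$ in dimension $kD$ with indices $k\nu_e$.

\subsection{The pencil}

We resolve the indeterminacy of $\psi$. This gives a smooth projective variety $X$ over $\Q$, isomorphic to $X_0$ away from $Y\cap B$, and a morphism $\psi:X\to\bP^1$. We write $F_z=\psi^{-1}(z)$ and $U=X\smin F_\infty$. Then $U$ contains $X_0\smin Y$ and is proper over $\A^1$.

\begin{Lemma}\label{lemPoles}
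The form $\Omega$ is regular on $X\smin F_0$. The forms $\omega_k$, for $k\geq1$, are regular on $U$.
\end{Lemma}

\proof
Let $E$ be a prime divisor of $X$. If all the $x_i$ are units along $E$, then $\Omega$ has no pole there. Otherwise, after a monomial change of coordinates, $x_2,\ldots,x_n$ are units and $x_1$ has order $d>0$. Then $\Omega$ has at most a simple pole along $E$, with residue
$$\pm d\cdot(d\log x_2\wedge\cdots\wedge d\log x_n)|_E.$$
If the residue is nonzero, the restrictions of $x_2,\ldots,x_n$ to $E$ are algebraically independent. The order of $\phi$ along $E$ is then $d$ times the least exponent of $x_1$ in $\phi$. This is negative, since the origin is interior to the Newton polytope. So all poles of $\Omega$ are simple and lie in $F_0$.
\endproof

Fix a finite subscheme $\Sigma\subset\A^1_\Q$ containing $0$ and the critical values of $\psi|_U$. It may be enlarged when convenient. Put $S=\A^1\smin\Sigma$ and $X_S=\psi^{-1}(S)$, and let $j:S\to\A^1$ be the inclusion. The map of pairs $(X_0\smin Y,B\smin Y)\to(U,\psi^{-1}\Sigma)$ and Lemma \ref{lemPoles} give
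\begin{equation}\label{newmodel}
I^\mm(k)=[H^n(U,\psi^{-1}\Sigma),\sigma,\omega_k].
\end{equation}

Let $\bH$ be the local system on $S(\C)$ with fibres $H_{n-1}(F_z,\Q)$. Writing $\Omega=d\log\psi\wedge\eta$, a local flat section $\gamma$ of $\bH\otimes\C$ has the holomorphic {\em period function}
\begin{equation}
p_\gamma(z)=\int_{\gamma_z}\eta .
\end{equation}
For a local system $\bL$ on $S(\C)$ we set
\begin{equation}
\cT(\bL)=H^1(\A^1,j_!\bL^\vee)^\vee .
\end{equation}
Let $\Theta\subset\C$ be an embedded tree with vertex set $\Sigma(\C)$ and with straight, oriented edges. The plane retracts onto $\Theta$. Hence $H^i(\A^1,j_!\bL^\vee)=0$ for $i\neq1$, and
\begin{equation}\label{tree}
\cT(\bL)=\bigoplus_{e\subset\Theta}\bL(e),
\end{equation}
where $\bL(e)$ is the space of flat sections over the open edge $e$. In particular $\cT$ is exact. We write elements of \eqref{tree} as $\sum_e e\otimes\gamma_e$.

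\begin{Lemma}\label{lemTree}
We have $H_n(U,\psi^{-1}\Sigma)=\cT(\bH)$. The period of $\omega_k$ on $e\otimes\gamma$ is the absolutely convergent integral $\int_e z^{k-1}p_\gamma(z)\,dz$.
\end{Lemma}

\proof
The first statement follows from proper base change and the Leray spectral sequence, which has only one nonzero column. Since $\psi$ is proper, the class $e\otimes\gamma$ is represented by a compact semialgebraic chain over the closed edge. Its boundary lies over the endpoints, and its slices over the open edge represent $\gamma$. The form $\omega_k$ is regular on this chain, and Fubini's theorem gives the formula.
\endproof

\section{Vanishing cycles and Leray coboundaries}

We now describe the two distinguished sections of $\bH$ and the relation between them.

\subsection{The positive cycle}

The function $\log\phi(e^y)$ on $\R^n$ is proper. Its Hessian is the covariance matrix of the exponents of $\phi$ for a positive weighting, so it is positive definite. Hence $\phi$ has a single critical point $x^*$ on $\R_+^n$, which is a nondegenerate minimum. Put $z_0=\psi(x^*)\in\Sigma(\C)$.

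For $0<z<z_0$ the set $\delta_z=F_z\cap\R_+^n$ is a sphere. We orient it so that $\rho=p_\delta$ is positive. The map $\psi$ is a submersion along each of these spheres. So the family extends to complex values of $z$ near the open interval $(0,z_0)$, including near the points of $\Sigma$ on that interval. Thus $\rho$ is holomorphic near $(0,z_0)$, and $\delta$ is a single-valued flat section of $\bH$ on the part of $S$ near that interval. We choose $\Theta$ to contain $[0,z_0]$, oriented from $0$ to $z_0$. Then
\begin{equation}\label{sigma}
\sigma=\sum_{e\subset[0,z_0]}e\otimes\delta,\qquad I(s)=\int_0^{z_0}z^{s-1}\rho(z)\,dz .
\end{equation}

By the Morse lemma there are holomorphic coordinates $w$ at $x^*$, real on $\R_+^n$, in which
$$\phi=z_0^{-1}\exp(w_1^2+\cdots+w_n^2),\qquad \Omega=J(w)\,dw,\quad J(0)>0.$$
With $u=\log(z_0/z)$, polar coordinates give
\begin{equation}\label{rholocal}
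\rho=u^{n/2-1}R(u),\qquad R(u)=\frac12\int_{S^{n-1}}J(\sqrt u\,\theta)\,d\theta .
\end{equation}
The odd terms of $J$ integrate to zero, so $R$ is holomorphic at $u=0$. Also $R(0)>0$.

\subsection{The variation of the generating series}\label{secVar}

Let $K$ be the compact torus $|x_i|=x_i^*$. On $K$ we have $|\phi|\leq1/z_0$. Equality requires all monomials of $\phi$ to have the same argument, and by Definition \ref{defAdm}(3) this happens only at $x^*$. Thus
\begin{equation}\label{fK}
f(z)=\frac1{(2\pi i)^n}\int_K\frac{\Omega}{1-z\phi}\qquad\text{for }|z|<z_0 .
\end{equation}
For a function or flat section given just to the left of $z_0$, we write $\Var$ for the amount by which it changes after one counterclockwise turn around $z_0$.

\begin{Proposition}\label{propVar}
The function $f$ continues analytically around $z_0$, and
\begin{equation}\label{varf}
\Var f=(-1)^n(2\pi i)^{1-n}\rho .
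\end{equation}
In particular, its radius of convergence is $z_0$.
\end{Proposition}

\proof
In the coordinates $w$, the torus $K$ is tangent to $i\R^n$ at $x^*$. We deform it near $x^*$ so that it coincides with $i\R^n$ in a small ball $O$. We can do this while keeping $|\phi|<1/z_0$ away from $x^*$, because the tangency error is quadratic. The deformation does not change \eqref{fK}.

The part of $K$ outside $O$ contributes a function holomorphic at $z_0$. By \eqref{rholocal}, the part inside contributes
$$\frac1{(2\pi)^n}\int_0^\epsilon\frac{v^{n/2-1}R(-v)}{1-e^{-u-v}}\,dv .$$
As $u$ turns counterclockwise around $0$, the pole $v=-u$ crosses the contour from below and ends at $v=e^{i\pi}u$. The dragged contour differs from the original one by a clockwise loop around this pole. The variation is therefore
$$(2\pi)^{-n}(-2\pi i)\,e^{i\pi(n/2-1)}u^{n/2-1}R(u),$$
which is \eqref{varf}.
\endproof

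Let $\fc$ be the path that runs along the real axis from $0$ to a point close to $z_0$, turns once counterclockwise around $z_0$, and returns to $0$ along the real axis.

\begin{Corollary}\label{corContour}
For $\operatorname{Re}s>0$ we have
\begin{equation}\label{contour}
I(s)=(-2\pi i)^{n-1}\int_\fc z^{s-1}f(z)\,dz ,
\end{equation}
where $f$ is continued analytically along $\fc$.
\end{Corollary}

\proof
On the way back the function is $f+\Var f$, which is analytic on $(0,z_0)$ by \eqref{varf}. The integral in the preceding proof is $O(|u|^{-1/2})$, so the contribution of the small circle tends to zero with its radius. What remains is $-\int_0^{z_0}z^{s-1}\Var f\,dz$. Now use \eqref{varf} and \eqref{sigma}.
\endproof

\subsection{The torus cycle}

We need \eqref{varf} as an identity of homology classes. For $z\in S$ let
$$\cL:H_{n-1}(F_z)\to H_n(X\smin F_z)$$
be the Leray coboundary. By Lemma \ref{lemPoles}, the form $\Omega/(1-z\phi)$ is regular on $X\smin F_z$. Its Poincar\'e residue is $\eta$, so
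\begin{equation}\label{leray}
\int_{\cL(\gamma)}\frac{\Omega}{1-z\phi}=2\pi i\,p_\gamma(z).
\end{equation}
Let $\bH^{\rm van}\subset\bH$ be the kernel of $H_{n-1}(F_z)\to H_{n-1}(X)$.

\begin{Lemma}\label{lemVan}
The local system $\bH$ is semisimple. The subsystem $\bH^{\rm van}$ has no nonzero monodromy invariants, and $\cL$ is injective on it.
\end{Lemma}

\proof
Deligne proved that the monodromy of a smooth projective family is semisimple, and that every invariant class in $H^{n-1}(F_z)$ comes from $X$, see \cite[4.2.6 and 4.1.1]{De}. Thus $\bH^{\rm van}$ is the kernel of the map from $\bH$ to its coinvariants. It is therefore the sum of the nontrivial simple summands of $\bH$. By the Gysin sequence, the kernel of $\cL$ is the image of $H_{n+1}(X)$, which consists of invariants.
\endproof

Choose a fixed point $o$ of the torus in $X_0$. By \eqref{chart} it does not lie on $Y$, and after rescaling $y_1$ by a unit we have $\psi=y_1^{b_1}\cdots y_n^{b_n}$ near $o$. For small $z\neq0$ consider the cycle
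$$\tau_z=\{y_1^{b_1}\cdots y_n^{b_n}=z,\ |y_1|=\cdots=|y_n|\}\subset F_z .$$
As $z$ runs through a small counterclockwise circle $\lambda$ of radius $\epsilon$ around $0$, these cycles sweep out an $n$-torus $K_\epsilon$, which generates $H_n(T)$. We orient $\tau$ so that $K_\epsilon$ is homologous to $K$ in $T$.

\begin{Proposition}\label{propTau}
The sections $\tau$ and $\delta$ lie in $\bH^{\rm van}$. The section $\tau$ extends to a single-valued flat section over $S\cap\{|z|<z_0\}$, and
\begin{equation}\label{vartau}
p_\tau=(2\pi i)^{n-1}f,\qquad \Var\tau=(-1)^n\delta .
\end{equation}
\end{Proposition}

\proof
The cycle $\tau_z$ lies in a polydisc and $\delta_z$ bounds a ball, so both vanish in $X$.

For $\epsilon'<|z|<\epsilon$ we have $\cL(\tau_z)=K_\epsilon-K_{\epsilon'}$. The torus $K_{\epsilon'}$ bounds in the region $|\psi|\leq\epsilon'$. On a fixed chain in $T$ with boundary $K_\epsilon-K$, the function $|\psi|$ has a positive lower bound. Hence $\cL(\tau_z)=K$ in $H_n(X\smin F_z)$ when $z$ is small enough. The cycle $K$ avoids $F_z$ for all $|z|<z_0$, so it defines a single-valued flat section there. The same is then true of $\tau$, by Lemma \ref{lemVan}. Equations \eqref{fK} and \eqref{leray} give $p_\tau$.

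Now let $z$ turn around $z_0$ on a sufficiently small circle. The part of $K$ outside the ball $O$, including its boundary, never meets $F_z$. The part inside can be carried along in $O\smin F_z$ with fixed boundary. So $\Var K$ comes from $H_n(O\smin F_z)$. This group is spanned by $\cL(\delta)$, since $O$ is contractible and the Milnor fibre $O\cap F_z$ retracts onto $\delta_z$. By Lemma \ref{lemVan}, $\Var\tau$ is a multiple of $\delta$. The multiple is determined by \eqref{varf}.
\endproof

\begin{Definition}
We denote by $\bV\subset\bH^{\rm van}$ the smallest local subsystem containing $\tau$.
\end{Definition}

By \eqref{vartau}, $\bV$ contains $\delta$ near $z_0$, and hence along the whole interval $(0,z_0)$. So \eqref{sigma} shows that
\begin{equation}\label{sigmaV}
\sigma\in\cT(\bV).
\end{equation}

\section{Motives of graph pencils}

The local system $\bV$ was defined topologically. We show that it is motivic and absolutely irreducible, and we deduce the two general theorems of the paper.

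\subsection{Motivic local systems}

We use the perverse Nori motives of Ivorra and Morel \cite{IM}. For each quasi-projective variety over $\Q$ they form an abelian category with a faithful exact functor to perverse sheaves. Over a point this is Nori's category. The derived categories have the six operations, and these commute with the Betti realization \cite{IM}, \cite{Te}, \cite{Tu}. A {\em motivic local system} on $S$ is an object that realizes to a local system, up to the usual shift. We need the following consequences of this formalism.

\begin{enumerate}
\item Motivic local systems are closed under kernels, tensor products and duals. Motives over $\Q$ define constant ones.
\item If $\bL$ is motivic, then $H^0(S,\bL)$, $H_1(S,\bL)$, $\cT(\bL)$ and the fibres at rational points are motives. These constructions are functorial and commute with tensoring by a constant motive. The inclusion of $H^0(S,\bL)$ in $\bL$ is motivic. In particular, the space $\Hom(\bL,\bL')$ of all morphisms of the underlying local systems is a motive, and the evaluation $\Hom(\bL,\bL')\otimes\bL\to\bL'$ is motivic.
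\item The local system $\bH$ is motivic. The identification in Lemma \ref{lemTree} is motivic, and so is the surjection $H_n(X_S)\to H_1(S,\bH)$ given by the Leray spectral sequence. Leray coboundaries along smooth divisors are motivic.
\end{enumerate}

Morphisms of motives induce morphisms of mixed Hodge structures, and so are strict for the weight filtration $W$.

\begin{Lemma}\label{lemAnchor}
The map $\gamma\mapsto\lambda\otimes\gamma$, from flat sections of $\bH$ along $\lambda$ to $H_1(S,\bH)$, is injective. The class $\lambda\otimes\tau$ spans a submotive isomorphic to $\Q(n)$.
\end{Lemma}

\proof
The space $S(\C)$ retracts onto a bouquet of circles, one of which is $\lambda$. This gives injectivity. The class $\lambda\otimes\tau$ is the image of $K_\epsilon\in H_n(X_S)$. This torus is the $n$-fold Leray coboundary of the rational point $o$ along the branches of $B$. It therefore spans the image of a morphism $\Q(n)\to H_n(X_S)$.
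\endproof

\subsection{The local system generated by the torus}

\begin{Proposition}\label{propMotivic}
The local subsystem $\bV\subset\bH$ is motivic.
\end{Proposition}

\proof
By Lemma \ref{lemAnchor}, the map $g\mapsto\lambda\otimes g\tau$ is a morphism of motives
$$\End(\bH)(n)\to H_1(S,\bH),$$
and it vanishes exactly when $g\tau=0$. So $\mathfrak a=\{g\in\End(\bH): g\tau=0\}$ is a submotive. Every element of $\mathfrak a$ vanishes on $\bV$. By semisimplicity, $\mathfrak a$ contains a projector whose kernel is $\bV$. Hence $\bV$ is the kernel of the motivic morphism $\bH\to\mathfrak a^\vee\otimes\bH$.
\endproof

Let $\phi'$ be a second admissible polynomial in $n$ variables, possibly equal to $\phi$. We mark the objects attached to it with a prime, and we use the same $\Sigma$ for both.

\begin{Proposition}\label{propRigid}
Every morphism of local systems $g:\bV\to\bV'$ satisfies $g\tau\in\Q\tau'$, and is motivic.
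\end{Proposition}

\proof
The motive $\Hom(\bV,\bV')$ embeds in $\Hom(\bV_z,\bV'_z)$ for a rational point $z$. So it is pure of weight zero. By Lemma \ref{lemAnchor}, $\lambda\otimes g\tau$ lies in $W_{-2n}H_1(S,\bH')$. By strictness it lifts to a class $\kappa\in W_{-2n}H_n(X'_S)$.

Consider the image of $\kappa$ in $W_{-2n}H_n(X'\smin F'_0)$. This space is dual to $\mathrm{gr}^W_{2n}H^n(X'\smin F_0')$, which has Hodge type $(n,n)$. Its dimension is thus at most that of the space of logarithmic $n$-forms on $X'\smin F'_0$. Such a form restricts to a logarithmic form on $T$, and is therefore a multiple of $\Omega$. So the dimension is at most one. The space contains $K'_\epsilon$, which is nonzero because $\Omega$ has a nonzero period on it. Hence, for some $q\in\Q$, the class $\kappa-qK'_\epsilon$ bounds in $X'\smin F'_0$.

Put $\gamma=g\tau-q\tau'$. The kernel of $H_n(X'_S)\to H_1(S,\bH')$ is represented by cycles in any one fibre. So we may represent $\kappa-qK'_\epsilon$ by a cycle lying over $\lambda$, with slices in the class $\gamma$. Let $C$ be a chain in $X'\smin F'_0$ that has this cycle as its boundary. Intersection of $C$ with the fibres gives a single-valued flat section of $\bH'$ on each of the two components of $S\smin\lambda$. The two sections differ by $\pm\gamma$ across $\lambda$. The inner one is zero, because $C$ is compact and avoids $F_0'$. So $\gamma$ extends to a single-valued section on the outer component, and hence on all of $S$. Since $\gamma\in\bV'$, Lemma \ref{lemVan} gives $\gamma=0$.

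Finally, $g$ is determined by $g\tau$. So $\Hom(\bV,\bV')(n)$ embeds in the motive $\Q(n)$ spanned by $\lambda\otimes\tau'$. Thus $\Hom(\bV,\bV')$ is zero or the unit motive, and its elements are motivic morphisms.
\endproof

\begin{Corollary}\label{corIrred}
The local system $\bV\otimes\C$ is irreducible, and the map $\gamma\mapsto p_\gamma$ is injective on it.
\end{Corollary}

\proof
The local system $\bV$ is semisimple, and $\End(\bV)=\Q$ by Proposition \ref{propRigid}. So it is absolutely irreducible. The sections with vanishing period function form a local subsystem. It does not contain $\tau$, so it is zero.
\endproof

\subsection{Moments and the coaction}

Let $M_\phi=\cT(\bV)^\vee$. By Proposition \ref{propMotivic}, this is a quotient motive of $H^n(U,\psi^{-1}\Sigma)$. Equations \eqref{newmodel} and \eqref{sigmaV} give
\begin{equation}\label{minimal}
I^\mm(k)=[M_\phi,\sigma,\omega_k].
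\end{equation}

\begin{Theorem}\label{thmCoaction}
Let $\phi$ be admissible and let $k_0\geq1$. The classes $\omega_k$ with $k\geq k_0$ span the de Rham realization of $M_\phi$. Consequently, the space
$$\cC_\phi=\langle I^\mm(k):k\geq1\rangle_\Q$$
is finite dimensional, is spanned by the $I^\mm(k)$ with $k\geq k_0$, and satisfies $\Delta\,\cC_\phi\subset\cC_\phi\otimes\cP^\dr$.
\end{Theorem}

\proof
Suppose that $\sum_e e\otimes\gamma_e\in\cT(\bV)\otimes\C$ annihilates all $\omega_k$ with $k\geq k_0$. Consider the complex measure on $\Theta$ that is equal to $z^{k_0-1}p_{\gamma_e}(z)\,dz$ on the edge $e$. By Lemma \ref{lemTree} it is finite and annihilates every polynomial in $z$. The compact set $\Theta$ has empty interior and connected complement. By Mergelyan's theorem, polynomials are dense in the continuous functions on $\Theta$. So the measure is zero, and each $p_{\gamma_e}$ vanishes. Corollary \ref{corIrred} gives $\gamma_e=0$ for all $e$.

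Hence the $\omega_k$ span the de Rham realization over $\C$, and therefore over $\Q$. By \eqref{minimal}, $\cC_\phi$ consists of all the symbols $[M_\phi,\sigma,\omega]$. It is stable under \eqref{coaction}.
\endproof

The dimension of this comodule can be bounded in terms of the sequence $a(r)$.

\begin{Proposition}\label{propRec}
Suppose that $\sum_{m=0}^dq_m(r)\,a(r+m)=0$ for all large $r$, where the $q_m\in\Q[r]$ are not all zero. Then
\begin{equation}\label{rec}
\sum_{m=0}^dq_m(-k)\,I^\mm(k-m)=0
\end{equation}
for all large $k$. In particular $\dim\cC_\phi\leq d$.
\end{Proposition}

\proof
Let $L=\sum_mq_m(z\,d/dz)\circ z^{-m}$. Then $Lf$ is a Laurent polynomial. So the map $\gamma\mapsto Lp_\gamma$ vanishes on $\Var\tau\neq0$. By irreducibility it vanishes on $\bV$.

Let $\cT_0\subset\cT(\bV)$ be the image of $H^1(S\cup\{0\},j_!\bV^\vee)^\vee$. This is a submotive. It consists of the classes of chains in $S$, with coefficients in $\bV$, whose only boundary is at $0$. Deform $\fc$ slightly to avoid $\Sigma\smin\{0\}$. Then $\fc\otimes\tau$ is such a chain, and its class is $\pm\sigma$ by \eqref{vartau}.

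Integrate $z^{k-1}Lp_\gamma\,dz=0$ by parts along a chain of this kind. The period functions and their derivatives have moderate growth at $0$, so there are no boundary terms when $k$ is large. It follows that $\sum_mq_m(-k)\,\omega_{k-m}$ vanishes on $\cT_0$. Since $\sigma\in\cT_0$, functoriality gives \eqref{rec}. The bound follows from Theorem \ref{thmCoaction}, with $k_0$ chosen beyond the roots of the coefficients.
\endproof

\subsection{Linear relations}

\begin{Theorem}\label{thmRelations}
Let $\phi_1,\ldots,\phi_m$ be admissible Laurent polynomials in $n$ variables, and let $c_1,\ldots,c_m\in\Q$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\sum_ic_i\,a_i(r)=0$ for all large $r$.
\item[(b)] $\sum_ic_i\,I_i^\mm(k)=0$ for all integers $k\geq1$.
\item[(c)] $\sum_ic_i\,I_i(s)=0$ for all $s>0$.
\item[(d)] $\sum_ic_i\,I_i(s)=0$ for infinitely many real $s\geq1$.
\end{enumerate}
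\end{Theorem}

\proof
Choose a common $\Sigma$, and divide the indices into classes $\Lambda$ according to the isomorphism type of $\bV_i$. By Proposition \ref{propRigid}, we can identify the $\bV_i$ in one class with a single $\bV_\Lambda$, by motivic isomorphisms under which the $\tau_i$ correspond.

By Proposition \ref{propTau}, $z_0$ is the first point of the positive axis around which $\tau$ has nontrivial monodromy. So $z_0$ is the same for all $i\in\Lambda$. By \eqref{vartau} the $\delta_i$ correspond, and then so do the $\sigma_i$.

Let $p^\Lambda$ be the combination $\sum_{i\in\Lambda}c_i\,p^i$ of the period maps on $\bV_\Lambda\otimes\C$. It is zero or injective. The images of the nonzero $p^\Lambda$ are pairwise non-isomorphic, nontrivial, irreducible monodromy representations. They are therefore linearly independent of each other and of the polynomials. We show that each of (a)--(d) is equivalent to
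\begin{enumerate}
\item[(e)] $p^\Lambda=0$ for every class $\Lambda$.
\end{enumerate}

Condition (a) says that $\sum_\Lambda p^\Lambda_\tau$ is a polynomial. By the independence just noted, this is equivalent to (e).

Assume (e). By Lemma \ref{lemTree}, the de Rham class $\sum_{i\in\Lambda}c_i\,\omega_{k,i}$ of the motive $\cT(\bV_\Lambda)^\vee$ has no nonzero periods, so it is zero. Then \eqref{minimal} gives (b), and \eqref{sigma} gives (c). Each of (b) and (c) implies (d).

Suppose that (e) fails. Let $z_*$ be the largest value of $z_0$ among the classes with $p^\Lambda\neq0$. The sum of the functions $p^\Lambda_\delta$ over the classes with $z_0=z_*$ is nonzero, by independence. It is real and of the form \eqref{rholocal}, with $R$ holomorphic and not identically zero. So it has a constant sign just to the left of $z_*$. As $s\to\infty$, this interval dominates the integral \eqref{sigma} for $\sum_ic_iI_i(s)$, which is therefore nonzero for large $s$. Being analytic, this function has finitely many zeros in $[1,\infty)$. So (d) fails.
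\endproof

\section{Residues of Feynman integrals}

We now return to graphs. By Lemma \ref{lemAdm}, the results above apply to every convergent weighted graph.

\begin{rem}
For a primitive graph, Schwinger's trick and the matrix-tree theorem give the classical formula
$$\int_{\bP^{4\ell-1}(\R)}\ \prod_{e=\{v,v'\}}|x_v-x_{v'}|^{-2}=\pi^{2\ell}P_\Gamma(1).$$
Here the points $x_v\in\R^4$ are taken modulo translations and dilations, and the measure is the standard projective volume form. The left side is the integral of the Poincar\'e residue of \cite{CM} over the real locus of the exceptional divisor above a point of the deepest diagonal. So the theorems below describe these residues. We do not use this formula.
\end{rem}

\subsection{Galois conjugates}

\begin{Theorem}\label{thmGraphCoaction}
Let $\Gamma$ be a convergent weighted graph. The motivic periods $P^\mm_\Gamma(k)$ of $\Gamma$ in the dimensions $kD$, with indices $k\nu_e$ and $k\geq1$, span a finite dimensional space $\cC_\Gamma$ that is stable under the motivic Galois group. Its dimension is at most the order of any nonzero linear recurrence with polynomial coefficients satisfied by $a_\Gamma(r)$.

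In particular, every Galois conjugate of the motivic period of a primitive graph is a rational linear combination of the motivic periods of the same graph in the dimensions $4,8,12,\ldots$.
\end{Theorem}

\proof
This is Theorem \ref{thmCoaction} together with Proposition \ref{propRec}, for $\phi=\phi_\Gamma$.
\endproof

\begin{Corollary}
Fix a loop order. The motivic periods of the primitive graphs of that order in all the theories $\phi\,\Box^k\phi+g\phi^4$ of dimension $4k$ span a comodule. The same holds for the theories $\phi\,\Box^k\phi+g\phi^3$ of dimension $6k$, where the graphs are those that are convergent for $D=6$ and $\nu_e=1$.
\end{Corollary}

\proof
Take the sum of the comodules $\cC_\Gamma$ over the graphs in question.
\endproof

\begin{rem}
The tetrahedron has period $6\zeta(3)$, whose conjugates are spanned by $\zeta^\mm(3)$ and $1$. In four dimensions the tetrahedron gives only the first of these. The values computed in \cite[Appendix E]{FT} for the corresponding integral in dimensions $4k$ are rational combinations of $\zeta(3)$ and $1$. So the missing conjugate appears in higher dimensions, as Theorem \ref{thmGraphCoaction} requires.
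\end{rem}

\subsection{Martin sequences}

A $4$-regular graph $G$ with $\ell+2\geq5$ vertices is called primitive if the graph $\Gamma=G\smin v$, obtained by deleting a vertex, is primitive. Let $G^{[r]}$ be the graph in which each edge of $G$ is replaced by $r$ parallel edges. The Martin sequence of $G$ is the sequence of Martin invariants $\mathsf M(G^{[r]})$, for $r\geq1$. Panzer and Yeats \cite{PY} prove that, for every choice of $v$,
\begin{equation}\label{martin}
\mathsf M(G^{[r]})=\frac{(r!)^{2\ell}}{(2r)!}\,a_\Gamma(r).
\end{equation}
The Hepp bound \cite{Pa} is the integral obtained from $P_\Gamma(1)$ by replacing $\Psi_\Gamma$ with its largest monomial at each point.

\begin{Theorem}\label{thmMartin}
The period of every primitive graph $\Gamma$ is given by \eqref{introFormula}, where $\fc$ turns around the positive point on the circle of convergence of the series.

Let $G$ and $G'$ be primitive $4$-regular graphs, and let $\Gamma=G\smin v$ and $\Gamma'=G'\smin v'$.
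\begin{enumerate}
\item If $G$ and $G'$ have the same Martin sequence, then $P_\Gamma(s)=P_{\Gamma'}(s)$ for all $s>0$, and $P^\mm_\Gamma(k)=P^\mm_{\Gamma'}(k)$ for all $k\geq1$. In particular they have the same period and the same motivic period. They also have the same Hepp bound.
\item If their Martin sequences differ, then $P_\Gamma(s)\neq P_{\Gamma'}(s)$ for all but finitely many real $s\geq1$.
\end{enumerate}
\end{Theorem}

\proof
Formula \eqref{introFormula} is Corollary \ref{corContour}, with $n=2\ell-1$ and $s=1$.

By Proposition \ref{propVar}, $\limsup a_\Gamma(r)^{1/r}$ is finite and positive. So \eqref{martin} gives
$$\limsup_{r\to\infty}\frac{\log\mathsf M(G^{[r]})}{r\log r}=2\ell-2 .$$
Thus the Martin sequence determines $\ell$, and then the sequence $a_\Gamma(r)$. The equalities of periods in (1) follow from Theorem \ref{thmRelations}.

Let $\phi^{\rm tr}$ be the maximum of the monomials of $\phi_\Gamma$, taken with coefficient one. The ratio $\phi_\Gamma/\phi^{\rm tr}$ is bounded above and below by positive constants. Rescaling logarithmic coordinates shows that $\int(\phi^{\rm tr})^{-s}\Omega$ is $s^{-n}$ times the Hepp bound. So the Hepp bound equals $\lim_{s\to0}s^nP_\Gamma(s)$, and this completes (1).

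For equal loop numbers, (2) follows from Theorem \ref{thmRelations}. For different loop numbers, \eqref{sigma} and \eqref{rholocal} give $P_\Gamma(s)\sim c\,z_0^s\,s^{-n/2}$ with $c>0$. The two analytic functions have different exponents $n$, so they differ for all large $s$.
\endproof

\begin{rem}
The completion, twist and duality identities hold for Martin sequences \cite{PY}. By Theorem \ref{thmMartin} they hold for motivic periods. More generally, Theorem \ref{thmRelations} shows that a linear identity between periods of the same loop order is motivic as soon as it holds in infinitely many of the dimensions $4k$. Its condition (a) can be decided by a finite computation, since the $a_\Gamma(r)$ are diagonals of rational functions and satisfy computable recurrences \cite{Li}.
\end{rem}

\subsection{Point counts}

Kontsevich's question was motivated by the hope that point counts over finite fields control the period. The graph hypersurface is the fibre $\phi_\Gamma=0$ of our pencil. When all fibres are counted, this hope is fulfilled. For a prime $p$ and $t\in\bF_p$, let $N_\Gamma(p,t)$ be the number of points of $T(\bF_p)$ with $\phi_\Gamma=t$.

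\begin{Corollary}
Let $\Gamma$ and $\Gamma'$ be convergent weighted graphs with the same number of edges. Suppose that, for infinitely many primes $p$,
$$N_\Gamma(p,t)\equiv N_{\Gamma'}(p,t)\pmod p\qquad\text{for all }t\in\bF_p .$$
Then $P^\mm_\Gamma(k)=P^\mm_{\Gamma'}(k)$ for all $k\geq1$.
\end{Corollary}

\proof
Fix $r\geq1$. For large $p$, the only exponent vector of $\phi_\Gamma^r$ divisible by $p-1$ is zero. Summing over the torus gives
$$\sum_{t\in\bF_p}t^rN_\Gamma(p,t)=\sum_{x\in T(\bF_p)}\phi_\Gamma(x)^r\equiv(-1)^na_\Gamma(r)\pmod p .$$
So the integers $a_\Gamma(r)$ and $a_{\Gamma'}(r)$ agree modulo infinitely many primes, and are equal. Now apply Theorem \ref{thmRelations}.
\endproof

\end{document}
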